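\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\Im{\mathop{\rm Im}\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Gap probability of the free Fermi gas in any dimension and the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hrule\vskip .3cm

\noindent{\bf Abstract }
We study the determinantal point process in $\R^d$ whose kernel is the Fourier transform of the indicator function of a convex body, the Fermi sea. For $d=1$ this is the sine process. Through a comparison with multilevel Toeplitz determinants, we prove that a dilated Lipschitz domain $s\Omega$ is free of points with probability $\exp(-(\cE+o(1))s^{d+1})$. The coefficient $\cE$ is the total integral of a mass function attached to an obstacle problem for the complex Monge-Amp\`ere equation. The same function gives the distribution, on the exponential scale, of the eigenvalues of Slepian's concentration operator. When the Fermi sea is the unit ball, we evaluate the total integral for every convex $\Omega$:
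\[
\cE=\frac{\omega_{d+1}}{(2\pi)^d}\int_\Omega\dist(x,\partial\Omega)\,dx,
\]
where $\omega_{d+1}$ is the volume of the unit ball of $\R^{d+1}$. This extends Dyson's law $e^{-s^2/2}$ to convex holes in all dimensions. As special consequences, we prove the asymptotics predicted for spherical holes, and we show that the ball has the largest decay rate among convex holes of given volume.

\vspace{.2in}\noindent{\it Keywords: Determinantal point processes; sine kernel; large gap asymptotics; Toeplitz determinants; complex Monge-Amp\`ere equation.}
\vskip .3cm\noindent\hrule\vskip 1cm

\tableofcontents

\section{Introduction and statement of results}

Few quantities in random matrix theory are as well understood as the probability of a gap in the bulk of the spectrum. For unitary ensembles it is the Fredholm determinant of the sine kernel $\frac{\sin(x-x')}{\pi(x-x')}$ on $(-s,s)$, and it is a Painlev\'e V tau-function \cite{JMMS}. As $s\to+\infty$, its logarithm is
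\begin{equation}\label{eq:dyson}
-\frac{s^2}{2}-\frac14\ln s+\frac{1}{12}\ln 2+3\zeta'(-1)+o(1).
\end{equation}
Dyson \cite{Dy} found the leading term by treating the eigenvalues as a charged fluid. That term was proved by Widom \cite{W94}, and the constant by Krasovsky \cite{Kr} and Ehrhardt \cite{Eh}. Several intervals were treated in \cite{DIZ}. At a Fisher-Hartwig singularity the sine kernel is replaced by the confluent hypergeometric kernel, for which the large gap asymptotics are due to Deift, Krasovsky and Vasilevska \cite{DKV}. Xu and Zhao \cite{XZ} wrote the logarithm of that determinant as an integral of the Hamiltonian of a coupled Painlev\'e V system, and recovered its asymptotics from the total integral. All these results are one-dimensional.

The sine process has a natural counterpart in every dimension. Let $\Gamma\subset\R^d$ be a compact convex set with the origin in its interior, and let
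\begin{equation}\label{eq:kernel}
K(x,x')=\frac1{(2\pi)^d}\int_\Gamma e^{i\xi\cdot(x'-x)}d\xi,\qquad x,x'\in\R^d.
\end{equation}
The determinantal process with this kernel describes free fermions in their ground state, with Fermi sea $\Gamma$. The standard case is the unit ball. For a bounded open set $\Omega\subset\R^d$, we denote by $K_s$ the operator with kernel \eqref{eq:kernel} on $L^2(s\Omega)$, and by $1>\lambda_1\geq\lambda_2\geq\cdots>0$ its eigenvalues. Then
\begin{equation}\label{eq:gap}
\mathrm{Pro}(\mbox{there are no points in } s\Omega)=\det(I-K_s)=\prod_k(1-\lambda_k).
\end{equation}

The operator $K_s$ is also Slepian's concentration operator \cite{Sl64}. Landau \cite{La} showed that about $(2\pi)^{-d}|\Omega||\Gamma|s^d$ of its eigenvalues are near $1$. The eigenvalues away from $0$ and $1$ are described by Widom's conjecture, proved by Sobolev \cite{So}; see \cite{MRS} for non-asymptotic bounds. These results do not determine \eqref{eq:gap}, which is governed by eigenvalues exponentially close to $1$.

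When $\Gamma$ and $\Omega$ are unit balls, Torquato, Scardicchio and Zachary \cite{TSZ} predicted that \eqref{eq:gap} decays like $\exp(-\kappa_ds^{d+1})$. Gouraud, Le Doussal and Schehr \cite{GLS} used the rotational symmetry to factor the determinant into Bessel-kernel determinants, and obtained by a Coulomb gas computation the value
\begin{equation}\label{eq:kappa}
\kappa_d=\frac{2}{(d+1)\,(d+1)!}.
\end{equation}
Their approach has recently been extended to positive temperature \cite{DLS}. It does not apply to holes without symmetry. For such holes, as far as we know, neither the existence of the decay rate nor its value was known. This contrasts with the Ginibre process, where a pair interaction is available and classical potential theory handles general shapes \cite{AR}.

On compact complex manifolds, Berman and Boucksom \cite{BB} showed that the complex Monge-Amp\`ere operator governs the Gram determinants of high powers of a line bundle. Berman \cite{Be} deduced large deviation principles for the corresponding determinantal processes, and Finski \cite{Fi} studied the small eigenvalues of Toeplitz operators in that setting. These theorems concern finitely many particles and perturbations of macroscopic size.

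In this paper we determine the leading asymptotics of \eqref{eq:gap}. As in \cite{XZ}, there are two steps. First, by way of Toeplitz determinants, we express the decay rate as the integral of a function $N(t)$ that comes from a model problem. This works for every convex $\Gamma$ and every Lipschitz $\Omega$. Second, we evaluate the total integral of $N$. For the Fermi ball and any convex hole, the outcome is that $-\ln\det(I-K_s)$ is asymptotically a dimensional constant times the integral over $s\Omega$ of the distance to the boundary; see Theorem \ref{thm:main}.

\subsection{The Monge-Amp\`ere obstacle problem}

Throughout, $\Omega$ is a nonempty bounded open set with Lipschitz boundary, not necessarily connected. We write $z=x+iy\in\CC^d$, and $h_\Gamma(y)=\max_{\xi\in\Gamma}\xi\cdot y$. Let $\cL_\Gamma$ be the class of plurisubharmonic (psh) functions $v$ on $\CC^d$ such that $v(z)-h_\Gamma(y)$ is bounded above. For a bounded real function $u$ on $\R^d$, we define
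\begin{equation}\label{eq:V}
V_u(z)=\sup\{v(z):\ v\in\cL_\Gamma,\ v\leq u\mbox{ on }\R^d\}.
\end{equation}
The functions $v$ in \eqref{eq:V} are called the competitors for $u$. For a continuous psh function $V$, the Monge-Amp\`ere measure of Bedford and Taylor \cite{BT76,BT82} is normalized as
\[
\MA(V)=\frac1{d!}(dd^cV)^d,\qquad dd^c=\frac i\pi\partial\bar\partial .
\]
We put $\mu_u=\MA(V_u)$. For $d=1$ this is $\frac1{2\pi}\Delta V_u$, the density of Dyson's fluid in the external field $u$. For $u=t\one_\Omega$ with $t\in\R$, we write $V_t$ and $\mu_t$, and we define the mass function
\begin{equation}\label{eq:N}
N(t)=\mu_t(\Omega)\quad\mbox{for } t\geq0,\qquad N(t)=\mu_t(\overline\Omega)\quad\mbox{for } t<0 .
\end{equation}

\begin{thm}\label{thm:model}
Let $u\in C_c(\R^d)$ or $u=t\one_\Omega$. Then $V_u$ is continuous and is itself a competitor for $u$, and $\mu_u$ is supported in $\R^d$. The function $N$ is continuous on $\R$, and $N(0)=(2\pi)^{-d}|\Omega||\Gamma|$.
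\end{thm}

\subsection{Gap probability and Monge-Amp\`ere-type formulas}

Let $\{x_j\}$ be the determinantal process with kernel \eqref{eq:kernel}. For a bounded real function $u$ of compact support, we set
\begin{equation}\label{eq:D}
D_s(u)=\mathbb E\exp\Big(-2s\sum_ju(x_j/s)\Big).
\end{equation}
The next theorem is the $d$-dimensional form of Dyson's fluid approximation.

\begin{thm}\label{thm:fluid}
For every real $u\in C_c(\R^d)$, we have
\begin{equation}\label{eq:fluid}
\lim_{s\to+\infty}\frac{\ln D_s(u)}{s^{d+1}}=-\Lambda(u),\qquad
\Lambda(u)=2\int_0^1\Big(\int u\,d\mu_{\tau u}\Big)d\tau .
\end{equation}
Moreover, the random measures $s^{-d}\sum_j\delta_{x_j/s}$ satisfy a large deviation principle in the vague topology, with speed $s^{d+1}$ and good rate function $\nu\mapsto\sup_{u\in C_c}\{\Lambda(u)-2\int u\,d\nu\}$.
\end{thm}

The analogue of the circular unitary ensemble is the Fermi gas on the torus $(\R/2\pi\Z)^d$ with occupied momenta $n\Gamma\cap\Z^d$. For small $a>0$, the probability that $a\Omega$ is empty is the multilevel Toeplitz determinant
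\begin{equation}\label{eq:toeplitz}
T_n(a)=\det\left(\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d\setminus a\Omega}e^{i(j-k)\cdot\theta}d\theta\right)_{j,k\in n\Gamma\cap\Z^d}.
\end{equation}

\begin{thm}\label{thm:gap}
The function $N$ is non-increasing and vanishes for large $t$. For every $t\in\R$, as $s\to+\infty$,
\begin{equation}\label{eq:thinned}
s^{-d-1}\ln\det\left(I-(1-e^{-2st})K_s\right)\to-2\int_0^tN(\tau)d\tau,
\end{equation}
\begin{equation}\label{eq:weyl}
s^{-d}\,\#\Big\{k:\ \frac{\lambda_k}{1-\lambda_k}>e^{2st}\Big\}\to N(t).
\end{equation}
The gap probability satisfies
\begin{equation}\label{eq:rate}
s^{-d-1}\ln\det(I-K_s)\to-\cE(\Omega,\Gamma),\qquad \cE(\Omega,\Gamma)=2\int_0^\infty N(t)dt\in(0,\infty).
\end{equation}
Likewise, $(na)^{-d-1}\ln T_n(a)\to-\cE(\Omega,\Gamma)$ whenever $a\to0^+$ and $na\to\infty$.
\end{thm}

\begin{rem}
For $d=1$ and a single interval, \eqref{eq:weyl} corresponds to Slepian's eigenvalue asymptotics \cite{Sl65}, and a much finer version of \eqref{eq:thinned} for $t>0$ is proved in \cite{BDIK}.
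\end{rem}

\subsection{Total integral of the mass function and large gap asymptotics}

We have no closed formula for $N(t)$. Even for an interval it involves elliptic integrals. Its total integral, however, turns out to be elementary. Let $\omega_m$ denote the volume of the unit ball of $\R^m$.

\begin{thm}\label{thm:total}
Let $\Gamma$ be the unit ball. Then
\begin{equation}\label{eq:total}
2\int_0^\infty N(t)dt\geq\frac{\omega_{d+1}}{(2\pi)^d}\int_\Omega\dist(x,\partial\Omega)\,dx,
\end{equation}
and equality holds if $\Omega$ is convex.
\end{thm}

Theorems \ref{thm:gap} and \ref{thm:total} together give our main result.

\begin{thm}\label{thm:main}
Let $\Gamma$ be the unit ball of $\R^d$, $d\geq1$, and let $\Omega$ be any bounded convex domain. Then, as $s\to+\infty$,
\begin{equation}\label{eq:main}
\ln\det(I-K_s)=-\frac{\omega_{d+1}}{(2\pi)^d}\,s^{d+1}\int_\Omega\dist(x,\partial\Omega)\,dx+o(s^{d+1}).
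\end{equation}
\end{thm}

The constant $\omega_{d+1}(2\pi)^{-d}$ equals $\frac12$, $\frac1{3\pi}$ and $\frac1{16\pi}$ for $d=1,2,3$. For $\Omega=(-1,1)$ we recover the first term of \eqref{eq:dyson}. For the unit ball the integral is $\omega_d/(d+1)$. Since $\omega_d\omega_{d+1}=2(2\pi)^d/(d+1)!$, this proves \eqref{eq:kappa}. For a rectangle with sides $b_1\leq b_2$ we get $\cE=b_1^2(3b_2-b_1)/(36\pi)$, and for a triangle with inradius $r$ we get $\cE=r|\Omega|/(9\pi)$.

\begin{cor}\label{cor:iso}
Let $\Gamma$ be the unit ball, and let $\Omega$ be convex with volume $\omega_dR^d$. Then $\cE(\Omega,\Gamma)\leq\kappa_dR^{d+1}$, with equality only if $\Omega$ is a ball.
\end{cor}

The proof of Theorem \ref{thm:total} also identifies the rate at which the largest eigenvalue tends to $1$. For an interval this is due to Fuchs \cite{Fu}.

\begin{cor}\label{cor:top}
Let $\Gamma$ be the unit ball, and let $\Omega$ be convex with inradius $r_0$. Then $\ln(1-\lambda_1)=-2r_0s+o(s)$ as $s\to+\infty$.
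\end{cor}

\begin{rem}
The eigenvalues $\lambda_k$ do not change if $\Omega$ or $\Gamma$ is translated, if $(\Omega,\Gamma)$ is replaced by $(A\Omega,A^{-T}\Gamma)$ with $A$ invertible, or if $\Omega$ and $\Gamma$ are interchanged. Hence Theorem \ref{thm:main} covers all pairs of convex bodies of which one is an ellipsoid. Convexity of $\Omega$ cannot be dropped from \eqref{eq:main}, as the case of two intervals shows \cite{DIZ}. We obtain only the leading term. We do not treat the lower-order terms, or the case where neither $\Omega$ nor $\Gamma$ is convex.
\end{rem}

The remaining sections are organized in the following way. Section \ref{sec:model} studies the model problem \eqref{eq:V} and proves Theorem \ref{thm:model}. In Section \ref{sec:toeplitz}, we compare the infinite gas with the gas on a large but fixed torus, where the theorem of Berman and Boucksom applies. This yields Theorem \ref{thm:fluid}, from which Theorem \ref{thm:gap} is deduced in Section \ref{sec:gap}. In Section \ref{sec:explicit}, we build a family of psh functions from the balls inscribed in $\Omega$, and use it to solve the model problem for convex polytopes and large $t$. Section \ref{sec:total} evaluates the total integral by deforming along this family, and contains the proofs of Theorem \ref{thm:total} and the corollaries.

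\section{Model problem and the Monge-Amp\`ere measure}\label{sec:model}

In this section we collect the facts from pluripotential theory that we need, and establish the regularity of $V_u$.

\subsection{Preliminaries}

The following statements hold for continuous psh functions; see \cite{BT76,BT82,Kl}.
\begin{description}
\item[(a)] The operator $\MA$ is local. It takes locally uniform convergence to vague convergence. A locally uniformly bounded family has uniformly bounded masses on each compact set.
\item[(b)] $\MA(V)=0$ in an open set if and only if $V$ is maximal there. This means that $v\leq V$ on the boundary of a relatively compact open subset implies $v\leq V$ inside, for every psh $v$. For any $V$ and any open ball in $\CC^d$, there is a continuous psh function $\widetilde V\geq V$ that equals $V$ outside the ball and is maximal inside.
\item[(c)] If $V(z)=F(y)$ with $F$ smooth and convex, then $\MA(V)=(2\pi)^{-d}\det F''(y)\,dx\,dy$. By approximation, $\MA(h_\Gamma(y))$ is $(2\pi)^{-d}|\Gamma|$ times Lebesgue measure on $\R^d$.
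\item[(d)] If $V\leq V'$, then $\MA(V)\leq\MA(V')$ on the set $\{V=V'\}$. This follows by applying (a) to $\max(V+\epsilon,V')$ as $\epsilon\to0^+$.
\end{description}

Let $v\in\cL_\Gamma$. The function $\zeta\mapsto v(x+\zeta y)-h_\Gamma(y)\Im\zeta$ is subharmonic and bounded above in the upper half-plane. The Phragm\'en-Lindel\"of principle gives $v(z)\leq h_\Gamma(y)+\sup_{\R^d}v$. Together with the definition \eqref{eq:V}, this shows that
\begin{equation}\label{eq:basic}
\inf u\leq V_u(z)-h_\Gamma(y)\leq\sup u,\qquad |V_u-V_{u'}|\leq\sup|u-u'| .
\end{equation}
In particular $V_0(z)=h_\Gamma(y)$. Also, $V_u$ increases with $u$.

\begin{lem}\label{lem:cone}
Let $\mathcal C\subset\R^d$ be a non-degenerate closed parallelepiped with a vertex at $x_0$. Let $v$ be psh with $v(z)\leq A(1+|y|)$ on $\CC^d$ and $v\leq0$ on $\mathcal C$. Then $v(x_0+w)\leq C|w|^{1/2}$ for all $w\in\CC^d$ with $|w|\leq1$. The constant $C$ depends only on $A$ and the congruence class of $\mathcal C$.
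\end{lem}

\begin{proof}
After a real affine change of variables, $x_0=0$, $\mathcal C=[0,1]^d$, and $w$ lies in a fixed polydisc on which $v\leq A'$. Consider a subharmonic function of one variable that is at most $A'$ on a disc containing $[0,1]$, and at most $m\geq0$ on $[0,1]$. By the two-constants theorem in the slit disc, it is at most $m+CA'|\zeta|^{1/2}$ at $\zeta$. We apply this to $w_1,\dots,w_d$ in turn.
\end{proof}

\begin{prop}\label{prop:cont}
Let $u$ be bounded and uniformly continuous. Then $V_u$ is a continuous competitor for $u$, and $\supp\mu_u\subset\{x\in\R^d:V_u(x)=u(x)\}$.
\end{prop}

\begin{proof}
Let $\epsilon>0$. Choose $r>0$ such that $u\leq u(x)+\epsilon$ on $x+[0,r]^d$ for all $x$. By Lemma \ref{lem:cone} and \eqref{eq:basic}, every competitor $v$ satisfies $v(x+w)\leq u(x)+2\epsilon$ for all real $x$, provided that $|w|$ is less than a number depending only on $u$, $\Gamma$ and $\epsilon$. For such $w$, the function $v(\cdot+w)-2\epsilon$ is again a competitor, so $V_u(z+w)\leq V_u(z)+2\epsilon$. Thus $V_u$ is uniformly continuous. It is therefore psh, and it is a competitor.

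Let $z_0$ be outside the closed set $\{x\in\R^d:V_u(x)=u(x)\}$. If $B$ is a small ball around $z_0$, then either $B\cap\R^d=\emptyset$ or $\sup_BV_u<\inf_{B\cap\R^d}u$. In both cases the modification $\widetilde V_u$ from (b) is a competitor. Hence $\widetilde V_u=V_u$ and $\mu_u(B)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}

Only $u=t\one_\Omega$ remains to be considered. For small $\delta>0$, choose continuous functions
\[
0\leq\psi_\delta^-\leq\one_\Omega\leq\psi_\delta^+\leq1
\]
that agree with $\one_\Omega$ at distance at least $\delta$ from $\partial\Omega$. The Lipschitz condition provides a parallelepiped $\mathcal C$, independent of $\delta$, with the following property. For every $x$ within distance $\delta$ of $\partial\Omega$, both $\Omega$ and its complement contain a congruent copy of $\mathcal C$ that stays at distance at least $\delta$ from $\partial\Omega$ and has a vertex within $O(\delta)$ of $x$.

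Let $v$ be a competitor for the larger of the two functions $t\psi_\delta^\pm$. On one of these two copies we have $v\leq\min(0,t)$. By Lemma \ref{lem:cone}, $v\leq\min(0,t)+C\delta^{1/2}$ at all real points within distance $\delta$ of $\partial\Omega$. So $v-C\delta^{1/2}$ is a competitor for the smaller function. It follows that
\begin{equation}\label{eq:unif}
V_{t\psi_\delta^\pm}\to V_t\quad\mbox{uniformly on }\CC^d\mbox{ as }\delta\to0^+ .
\end{equation}
Thus $V_t$ is a continuous competitor, and $\mu_t$ is supported in $\R^d$.

Every point of $\supp\mu_t$ is a limit of points of $\supp\mu_{t\psi_\delta^+}$, at which $V_{t\psi^+_\delta}=t\psi^+_\delta$. Hence $V_t=t\one_\Omega$ on $\supp\mu_t\setminus\partial\Omega$, and $V_t$ lies between $0$ and $t$ on $\supp\mu_t\cap\partial\Omega$. By continuity, $V_t\leq\min(0,t)$ on $\partial\Omega$. Therefore, on $\supp\mu_t$,
\begin{equation}\label{eq:contact}
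V_t=t\one_\Omega\quad\mbox{if } t\geq0,\qquad V_t=t\one_{\overline\Omega}\quad\mbox{if } t<0 .
\end{equation}

Fix $\chi\in C_c(\R^d)$ equal to $1$ near $\overline\Omega$. By \eqref{eq:contact} and Proposition \ref{prop:cont},
\[
tN(t)=\int\chi V_t\,d\mu_t,\qquad t\int\psi_\delta^\pm\,d\mu_{t\psi_\delta^\pm}=\int\chi V_{t\psi_\delta^\pm}\,d\mu_{t\psi_\delta^\pm}.
\]
The first identity, with \eqref{eq:basic} and (a), shows that $N$ is continuous for $t\neq0$. It is continuous at $0$ because $\mu_t\to\mu_0$ vaguely and $\mu_0(\partial\Omega)=0$. The value $N(0)$ is given by (c). This proves Theorem \ref{thm:model}.

For later use, we note that the two identities and \eqref{eq:unif} give
\begin{equation}\label{eq:Napprox}
\lim_{\delta\to0^+}\int\psi_\delta^\pm\,d\mu_{t\psi_\delta^\pm}=N(t),\qquad t\neq0 .
\end{equation}
By (a), these integrals are bounded uniformly in $\delta$ and in $t$ from a bounded set.

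\section{Asymptotics of the Toeplitz and Fredholm determinants}\label{sec:toeplitz}

Let $H_s\subset L^2(\R^d)$ be the Paley-Wiener space of the functions $f(x)=\int_{s\Gamma}e^{-i\xi\cdot x}\hat f(\xi)d\xi$ with $\hat f\in L^2(s\Gamma)$. We say that such functions have spectrum in $s\Gamma$. Let $\Pi_s$ be the orthogonal projection onto $H_s$. After rescaling, $K_s$ becomes $\one_\Omega\Pi_s\one_\Omega$, and
\begin{equation}\label{eq:Ddet}
D_s(u)=\det\left(I+\Pi_s(e^{-2su}-1)\Pi_s\right).
\end{equation}

We write $Q_r=[-r,r]^d$ and $B_r=\{x\in\R^d:|x|\leq r\}$. For a convex body $P$ and $L>0$, let $H_s^{P,L}\subset L^2(Q_{L/2})$ be the span of the periodic functions $e^{-i\xi\cdot x}$ with $\xi\in sP\cap\frac{2\pi}L\Z^d$. For $u$ supported in the interior of $Q_{L/2}$, we define $D_s^{P,L}(u)$ by \eqref{eq:Ddet} with the projection onto $H_s^{P,L}$. This is a multilevel Toeplitz determinant with symbol $e^{-2su}$. Both determinants decrease when $u$ increases.

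We let $V_u^{P,L}$ be the function \eqref{eq:V} for the body $P$ and the $L\Z^d$-periodic extension of $u$, and we let $\mu_u^{P,L}$ be its Monge-Amp\`ere measure. For continuous $u$, Proposition \ref{prop:cont} applies to it. Since $V_u^{P,L}$ is periodic, it is also the largest periodic competitor.

\subsection{Toeplitz determinants on a fixed torus}

We call $(P,L)$ a toric pair if $\frac L{2\pi}P$ is a lattice polytope with a smooth normal fan. Every convex body is a limit of rational polytopes with smooth normal fans. To see this, add to a rational polytope a small rational multiple of a lattice polytope whose fan is a smooth refinement of its normal fan \cite[Chapter 11]{CLS}. Each such polytope belongs to toric pairs with arbitrarily large $L$.

\begin{prop}[Berman and Boucksom \cite{BB}]\label{prop:BB}
Let $(P,L)$ be a toric pair, and let $u,v$ be continuous and supported in the interior of $Q_{L/2}$. Then, as $n\to\infty$ through the integers,
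\begin{equation}\label{eq:BB}
\frac1{n^{d+1}}\ln\frac{D_n^{P,L}(u+v)}{D_n^{P,L}(u)}\to-2\int_0^1\Big(\int_{Q_{L/2}}v\,d\mu_{u+\tau v}^{P,L}\Big)d\tau .
\end{equation}
\end{prop}

\begin{proof}
We explain how this is contained in \cite[Theorems A and B]{BB}. Those theorems concern a big line bundle on a compact complex manifold, a non-pluripolar compact set, continuous weights $\phi$, and a measure on that set with the Bernstein-Markov property for these weights. Let $N_n$ be the dimension of the space of sections of the $n$th power of the bundle, and form the Gram determinant of a basis with the weight $e^{-2n\phi}$. Theorem A states that $-(2nN_n)^{-1}$ times the logarithm of a ratio of two such determinants tends to the difference of the equilibrium energies. Theorem B states that the derivative of this energy with respect to $\phi$ is the Monge-Amp\`ere measure, normalized to mass one, of the upper envelope of the psh weights that lie below $\phi$ on the compact set.

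The polytope $P_0=\frac L{2\pi}P$ defines a smooth projective toric variety with an ample line bundle. In the coordinates $e^{-2\pi iz_j/L}$, the sections of its $n$th power are the elements of $H_n^{P,L}$, and its psh weights are the periodic elements of $\cL_P$. We take the real torus with its Haar measure. The envelope is then $V_u^{P,L}$. We have $N_n\sim|P_0|n^d$, and $\mu_u^{P,L}$ has mass $|P_0|$ per period. This gives \eqref{eq:BB}, once we have checked the Bernstein-Markov property.

Extend $u$ periodically. Let $\eta>0$, $x^0\in\R^d$ and $q(x)=\prod_j\cos^2(\pi(x_j-x_j^0)/L)$. For a large integer $A$, independent of $x^0$, we have $q(x)^A\leq e^{\eta+u(x^0)-u(x)}$. If $f\in H_n^{P,L}$, then $fq^{An}$ is a trigonometric polynomial with $O(n^d)$ terms. Hence
\[
|f(x^0)|e^{-nu(x^0)}\leq Cn^{d/2}e^{-nu(x^0)}\|fq^{An}\|_{L^2}\leq Cn^{d/2}e^{\eta n}\|fe^{-nu}\|_{L^2},
\]
which is the required property.
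\end{proof}

\subsection{Comparison of the model problems}

We have to interchange the limits $s\to\infty$ and $L\to\infty$. The tool is multiplication by a rapidly decaying function of small exponential type, a device familiar from sampling theory.

Fix $u\in C_c(\R^d)$, a radius $R\geq1$ with $\supp u\subset B_R$, and a number $M\geq2\sup|u|+1$. We call $(\delta,P,L)$ admissible if $0<\delta\leq\frac12$, $L\geq8R$, and
\begin{equation}\label{eq:adm}
(1-\delta)\Gamma+Q_{7M/L}\subset P,\qquad(1-\delta)P+Q_{7M/L}\subset\Gamma .
\end{equation}
For given $\delta$, this holds when $P$ is close enough to $\Gamma$ and $L$ is large enough. We set
\[
G(z)=\prod_{j=1}^d\frac{\sin(6z_j/L)}{6z_j/L}.
\]
Then
\begin{equation}\label{eq:G}
|G(z)|\leq\exp\big(h_{Q_{6/L}}(y)\big),\qquad |G|\leq\frac1{3|m|_\infty}\quad\mbox{on } Q_{L/2}+Lm,\quad m\in\Z^d\setminus\{0\}.
\end{equation}
We also put
\[
\omega=\sup_x|u(x)-u((1-\delta)x)|,\qquad\epsilon=\omega+(M+1)\max_{B_{2R}}|\ln G| .
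\]
Both quantities tend to $0$ as $\delta\to0$ and $L\to\infty$.

\begin{lem}\label{lem:env}
Along admissible triples with $\delta\to0$ and $L\to\infty$, we have $V_u^{P,L}\to V_u$ locally uniformly on $\CC^d$.
\end{lem}

\begin{proof}
Let $v$ be a competitor in one of the two problems. We claim that
\[
v((1-\delta)z)+M\ln|G(z)|-\omega
\]
is a competitor in the other. The growth condition follows from \eqref{eq:adm} and \eqref{eq:G}. On $Q_{L/2}$ the function is at most $u((1-\delta)x)-\omega\leq u(x)$. On the rest of $\R^d$ it is at most $\sup|u|-M\leq-\sup|u|$. This proves the claim. Since $V_u$ is continuous and $\ln|G|\to0$ locally uniformly, the lemma follows.
\end{proof}

\subsection{Comparison of the determinants}

\begin{lem}\label{lem:det}
There are constants $C$ and $s_0$, depending only on $\Gamma$, $R$ and $M$, such that
\[
\left|\ln D_s(u)-\ln D_s^{P,L}(u)\right|\leq C(\epsilon s+1)s^d
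\]
for all $s\geq s_0$ and all admissible triples with $\epsilon\leq\frac12$.
\end{lem}

\begin{proof}
Let $H$ be either of the spaces $H_s$ and $H_s^{P,L}$, let $\Pi$ be the projection onto it, and let $H'$ be the other space. We write $\|f\|_u$ for the $L^2$ norm of $fe^{-su}$, taken over $\R^d$ or $Q_{L/2}$ as appropriate. Let $\sigma_1^+\geq\sigma_2^+\geq\cdots$ be the eigenvalues of $\Pi e^{-2su}\Pi$ on $H$ that exceed $1$, and let $\sigma_1^-\leq\sigma_2^-\leq\cdots$ be those below $1$. We complete both lists by ones. The determinant is $\prod_j\sigma_j^+\sigma_j^-$.

We first show that only $O(s^d)$ factors matter. Since $P\subset2\Gamma$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:point}
|f(z)|\leq Cs^{d/2}e^{Cs|y|}\|f\|_0,\qquad f\in H .
\end{equation}
The functions that vanish to order $m$ at the origin form a subspace of codimension at most $m^d$. By the Schwarz lemma in the complex ball of radius $2R$, they satisfy $\max_{B_R}|f|\leq2^{-m}e^{Cs}\|f\|_0$. So the $(m^d+1)$st eigenvalue of $\Pi\one_{B_R}\Pi$ is at most $4^{-m}e^{Cs}$. Since $|e^{-2su}-1|\leq e^{Ms}\one_{B_R}$, the min-max principle gives a bound of the same form for $|\sigma^\pm_{m^d+1}-1|$. Hence there is a constant $A$ such that
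\begin{equation}\label{eq:tail}
\sum_{j>As^d}|\ln\sigma_j^\pm|\leq1 .
\end{equation}

Next we define a linear map $S:H\to H'$. Put $G_s=G^{\lceil Ms\rceil}$ and $f_\delta(x)=f((1-\delta)x)$. For large $s$, the spectrum of $G_s$ lies in $sQ_{7M/L}$. We set
\[
Sf=G_sf_\delta\quad\mbox{if } H=H_s^{P,L},\qquad Sf=\sum_{m\in\Z^d}(G_sf_\delta)(\cdot+Lm)\quad\mbox{if } H=H_s .
\]
By \eqref{eq:adm} and Poisson summation, $Sf\in H'$. On each cube $Q_{L/2}+Lm$, the $L^2$ norm of $f_\delta$ is at most $2^{d/2}\|f\|_0$. In both cases, \eqref{eq:G} therefore gives
\begin{equation}\label{eq:S}
Sf=\one_{Q_{L/2}}G_sf_\delta+r,\qquad\|r\|_0\leq Ce^{-Ms}\|f\|_0 .
\end{equation}
Let $u'\in\{0,u\}$. By the choice of $M$, $\|r\|_{u'}\leq Ce^{-s}\|f\|_{u'}$. Thus
\begin{equation}\label{eq:Sbounds}
e^{-\epsilon s}\|\one_{B_R}f\|_{u'}-Ce^{-s}\|f\|_{u'}\leq\|Sf\|_{u'}\leq Ce^{\epsilon s}\|f\|_{u'} .
\end{equation}

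Now let $(u',u'')$ be $(u,0)$ or $(0,u)$, and suppose that $f\neq0$ and $\|f\|_{u'}\geq2\|f\|_{u''}$. The two weights agree outside $B_R$, so $\|\one_{B_R}f\|_{u'}\geq\frac12\|f\|_{u'}$. For $s\geq s_0$, \eqref{eq:Sbounds} then shows that $Sf\neq0$ and
\[
\frac{\|Sf\|_{u'}}{\|Sf\|_{u''}}\geq\frac{e^{-2\epsilon s}}{C}\,\frac{\|f\|_{u'}}{\|f\|_{u''}} .
\]
If $|\ln\sigma_j^\pm(H)|\geq\ln4$, we apply this on the span of the eigenvectors belonging to $\sigma_1^\pm,\dots,\sigma_j^\pm$. The min-max principle gives
\[
|\ln\sigma_j^\pm(H')|\geq|\ln\sigma_j^\pm(H)|-4\epsilon s-C .
\]
If $|\ln\sigma_j^\pm(H)|<\ln4$, this inequality is trivial. It also holds with $H$ and $H'$ interchanged. Summing over $j\leq As^d$ and using \eqref{eq:tail}, we obtain the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fluid}}

Let $u,v\in C_c(\R^d)$. Choose $R$ and $M$ that serve for all $u+\tau v$ with $0\leq\tau\leq1$. Take admissible triples with $(P,L)$ toric, $\delta\to0$ and $L\to\infty$. By Lemma \ref{lem:env}, (a) and dominated convergence, the right-hand side of \eqref{eq:BB} tends to the same expression with $\mu_{u+\tau v}$. Lemma \ref{lem:det} then gives
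\begin{equation}\label{eq:two}
\lim_{n\to\infty}\frac1{n^{d+1}}\ln\frac{D_n(u+v)}{D_n(u)}=-2\int_0^1\Big(\int v\,d\mu_{u+\tau v}\Big)d\tau .
\end{equation}
The case $u=0$ proves \eqref{eq:fluid} for integer $s$. By \eqref{eq:two}, \eqref{eq:basic} and (a), the functional $\Lambda$ is G\^ateaux differentiable, with derivative $2\mu_u$ at $u$.

For real $s$, put $n=\lfloor s\rfloor$. Then $D_s(u)=D_n(u_s)$ with $u_s(x)=\frac snu(\frac nsx)$. Fix a nonnegative $\chi\in C_c(\R^d)$ equal to $1$ near $\supp u$. For every $\eta>0$ and large $s$, we have $u-\eta\chi\leq u_s\leq u+\eta\chi$. Since $\Lambda(u\pm\eta\chi)\to\Lambda(u)$ as $\eta\to0$, \eqref{eq:fluid} follows.

The measures $s^{-d}\sum_j\delta_{x_j/s}$ are exponentially tight. Indeed, the sets $\{\nu\geq0:\nu(B_j)\leq M_j,\ j\geq1\}$ are vaguely compact, and the finiteness of $\Lambda$ and Chebyshev's inequality control their complements. An exponentially tight family with a finite and G\^ateaux differentiable limiting logarithmic Laplace transform satisfies the large deviation principle, with the Legendre transform as its rate function \cite[Corollary 4.6.14]{DZ}. This finishes the proof of Theorem \ref{thm:fluid}.

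\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

The determinant in \eqref{eq:thinned} is $D_s(t\one_\Omega)$, and it lies between $D_s(t\psi_\delta^-)$ and $D_s(t\psi_\delta^+)$. By \eqref{eq:Napprox} and dominated convergence,
\[
\Lambda(t\psi_\delta^\pm)=2\int_0^t\Big(\int\psi_\delta^\pm\,d\mu_{\tau\psi_\delta^\pm}\Big)d\tau\to2\int_0^tN(\tau)d\tau\quad\mbox{as }\delta\to0^+ .
\]
So \eqref{eq:thinned} follows from Theorem \ref{thm:fluid}.

Define $t_k$ by $\lambda_k/(1-\lambda_k)=e^{2st_k}$. The left-hand side of \eqref{eq:thinned} is convex in $t$, and its limit is continuously differentiable. Hence $N$ is non-increasing, and the derivatives converge:
\[
n_s(t):=s^{-d}\sum_k\frac1{1+e^{2s(t-t_k)}}\to N(t).
\]
For $\eta>0$, a termwise comparison shows that
\[
n_s(t+\eta)-2e^{-2s\eta}n_s(t)\leq s^{-d}\,\#\{k:t_k>t\}\leq(1+e^{-2s\eta})\,n_s(t-\eta).
\]
Since $N$ is continuous, this proves \eqref{eq:weyl}.

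To pass to $t=\infty$ we need a crude lower bound for $1-\lambda_1$. By Fuchs' theorem \cite{Fu}, the largest eigenvalue of the sine kernel on $(-c,c)$ is $1-4\sqrt{\pi c}\,e^{-2c}(1+o(1))$ as $c\to\infty$. We apply this on each line parallel to a coordinate axis. For every $R$, it gives a constant $C_R$ such that
\begin{equation}\label{eq:remez}
\|f\|_0\leq e^{C_Rs}\|\one_{\R^d\setminus B_R}f\|_0,\qquad f\in H_s,\quad s\geq1 .
\end{equation}
If $\Omega\subset B_R$, then $1-\lambda_1\geq e^{-2C_Rs}$. Since $\sum_k\lambda_k=O(s^d)$, we obtain for $t>C_R$
\begin{equation}\label{eq:ratio}
\frac{\det\left(I-(1-e^{-2st})K_s\right)}{\det(I-K_s)}=\prod_k\Big(1+\frac{e^{-2st}\lambda_k}{1-\lambda_k}\Big)\to1 .
\end{equation}
Thus $N(t)=0$ for $t>C_R$, and \eqref{eq:rate} holds. The rate is positive because $N(0)>0$.

Finally we consider \eqref{eq:toeplitz}. Put $s=na$ and $L=2\pi/a$. After rescaling, $T_n(a)=\det(I-\Pi\one_\Omega\Pi)$, where $\Pi$ is the projection onto $H_s^{\Gamma,L}$. For each fixed $\delta$, the triple $(\delta,\Gamma,L)$ is admissible when $a$ is small. By Lemma \ref{lem:det}, formula \eqref{eq:fluid} holds for $D_s^{\Gamma,L}(u)$, and so does \eqref{eq:thinned}, by the argument above.

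It remains to obtain the analogue of \eqref{eq:ratio}. The trace of $\Pi\one_\Omega\Pi$ is again $O(s^d)$. We use the map $S$ with $u=0$, $\delta=\frac12$, $\Omega\subset B_R$ and $M=C_{2R}+1$. Suppose that some $f\in H_s^{\Gamma,L}$ with $\|f\|_0=1$ had norm at most $e^{-Ms}$ on $Q_{L/2}\setminus\Omega$. By \eqref{eq:S} and \eqref{eq:Sbounds}, we would have
\[
\|Sf\|_0\geq\tfrac14e^{-s/2},\qquad\|\one_{\R^d\setminus B_{2R}}Sf\|_0\leq Ce^{-Ms}.
\]
For large $s$ this contradicts \eqref{eq:remez}. So the eigenvalues of $\Pi\one_\Omega\Pi$ are at most $1-e^{-2Ms}$, and \eqref{eq:ratio} holds on the torus for $t>M$. Theorem \ref{thm:gap} is proved.

\section{Explicit solutions for convex holes}\label{sec:explicit}

From now on $\Gamma$ is the unit ball, so that $V_0(z)=|y|$. We write
\[
\varrho(x)=\dist(x,\R^d\setminus\Omega),\qquad r_0=\max\varrho,\qquad\cO=\CC^d\setminus(\R^d\setminus\Omega).
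\]
Let $\mathcal V$ be the class of continuous psh functions $U\geq V_0$ such that $U-V_0$ vanishes on $\R^d\setminus\Omega$ and tends to $0$ at infinity.

\begin{lem}\label{lem:decay}
$V_t\in\mathcal V$ for all $t\geq0$.
\end{lem}

\begin{proof}
Only the decay needs proof. For $y\neq0$, the function $\zeta\mapsto V_t(x+\zeta y/|y|)-\Im\zeta$ is bounded and subharmonic in the upper half-plane. Its boundary values are at most $t$ on a set of length at most $\operatorname{diam}\Omega$, and they vanish elsewhere. Estimating the Poisson integral at $\zeta=i|y|$, we obtain $V_t(z)-|y|\leq t\operatorname{diam}\Omega/(\pi\dist(z,\Omega))$.
\end{proof}

\subsection{Functions attached to inscribed balls}

For $c\in\R^d$ and $r\geq0$, we define
\[
v_{c,r}(z)=\left|\Im\sqrt{(z-c)^2-r^2}\right|,\qquad(z-c)^2=\sum_{j=1}^d(z_j-c_j)^2 .
\]
This function is psh, because $|\Im\sqrt\zeta|$ is subharmonic. It is jointly continuous in $(z,c,r)$, and it vanishes at real points with $|x-c|\geq r$. For $t>0$, put
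\begin{equation}\label{eq:Phi}
\Phi_{z,t}(c)=t^2-|y|^2+|x-c|^2-\frac{((x-c)\cdot y)^2}{t^2}.
\end{equation}
If $(z-c)^2-r^2=(\alpha+it)^2$ with $\alpha\in\R$ and $t>0$, then
\begin{equation}\label{eq:alpha}
\alpha t=(x-c)\cdot y,\qquad r^2=\Phi_{z,t}(c).
\end{equation}
Since $\Phi_{z,t}(c)$ is strictly increasing in $t$, we have for all $t>0$
\begin{equation}\label{eq:level}
v_{c,r}(z)\leq t\quad\Longleftrightarrow\quad r^2\leq\Phi_{z,t}(c).
\end{equation}
(When $v_{c,r}(z)=0$, both sides hold.) It follows that $v_{c,r}$ increases with $r$, and that $v_{c,r}(z)\leq\sqrt{|y|^2+r^2}$, with equality for $c=x$.

For $\tau\geq0$, we take the envelope over the balls of radius at most $\tau$ contained in $\Omega$:
\begin{equation}\label{eq:W}
W_\tau(z)=\max\Big\{|y|,\ \max_{c\in\overline\Omega}v_{c,\min(\tau,\varrho(c))}(z)\Big\}.
\end{equation}
The function $W_\tau$ is continuous and psh, and it increases with $\tau$. We have $W_0=V_0$, and $W_\tau=W_{r_0}$ for $\tau\geq r_0$. Moreover, $W_\tau$ is a competitor for $r_0\one_\Omega$. Hence
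\begin{equation}\label{eq:WV}
W_\tau\leq V_T\quad\mbox{for } T\geq r_0,
\end{equation}
and $W_\tau\in\mathcal V$ by Lemma \ref{lem:decay}.

Let $F_\tau(y)=\sqrt{|y|^2+\tau^2}$, so that $W_\tau\leq F_\tau$. For $\tau>0$, equality holds on the tube $X_\tau=\{z:\varrho(x)\geq\tau\}$. The set $\{\varrho=\tau\}$ has Lebesgue measure zero, because $|\nabla\varrho|=1$ almost everywhere in $\Omega$. By (a), (c) and (d), we conclude that
\begin{equation}\label{eq:tube}
\MA(W_\tau)=(2\pi)^{-d}\det F_\tau''(y)\,dx\,dy\quad\mbox{on } X_\tau .
\end{equation}

\subsection{Analytic discs and maximality}

We now show that, for a convex polytope, $\MA(W_\tau)$ has no other mass in $\cO$. We do so by finding complex conics along which $W_\tau$ is harmonic. A similar use of complex ellipses, for the extremal function of a real convex body with logarithmic growth, appears in \cite{Lu,BLM}.

\begin{lem}\label{lem:disc}
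Let $\Omega$ be a convex polytope, $\tau>0$ and $z\in\cO\setminus X_\tau$. Then there is a non-constant holomorphic map $\gamma$ from the unit disc to $\CC^d$ such that $\gamma(0)=z$ and $W_\tau\circ\gamma$ is harmonic.
\end{lem}

\begin{proof}
Write $\Omega=\{\ell_1>0,\dots,\ell_m>0\}$, where the $\ell_j$ are affine with $|\nabla\ell_j|=1$. The function $g=\min(\tau,\ell_1,\dots,\ell_m)$ is concave on $\R^d$. It equals $\min(\tau,\varrho)$ on $\overline\Omega$ and is negative outside.

Suppose first that $W_\tau(z)=|y|$. Then $y\neq0$, since $W_\tau>0$ on $\Omega$. The quantity $\Phi_{z,|y|}(c)$ is the squared distance from $c$ to the line $x+\R y$. By \eqref{eq:level}, the equality $W_\tau(z)=|y|$ therefore holds exactly when this line misses $\Omega$. This condition is the same for all points $x+\zeta y$ with $\Im\zeta>0$. So $W_\tau(x+\zeta y)=|y|\Im\zeta$, which is harmonic near $\zeta=i$.

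Suppose now that $t=W_\tau(z)>|y|$. Let $c$ attain the maximum in \eqref{eq:W}, and put $r=g(c)$. We can write
\[
\Phi_{z,t}(c')=t^2-|y|^2+(c'-x)\cdot A(c'-x),\qquad0<A=I-t^{-2}yy^T\leq I .
\]
Hence $\varphi=\sqrt{\Phi_{z,t}}$ is a smooth positive convex function on $\R^d$, with $|\nabla\varphi|<1$. By \eqref{eq:alpha} and \eqref{eq:level}, we have $g\leq\varphi$ everywhere and $g(c)=\varphi(c)$. Thus $r>0$, and
\begin{equation}\label{eq:q}
q=\nabla\varphi(c)=r^{-1}A(c-x)
\end{equation}
belongs to the superdifferential $\partial g(c)$ of the concave function $g$.

The set $\partial g(c)$ is the convex hull of the gradients of those affine functions that attain the minimum at $c$. Its vertices are unit vectors, together possibly with $0$ if $g(c)=\tau$. We know that $|q|<1$. If $q=0$, then $c=x$, and $g(c)<\tau$ because $z\notin X_\tau$. So $q$ is not a vertex. Consequently, there is $e\in\R^d\setminus\{0\}$ such that
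\begin{equation}\label{eq:segment}
q+\theta e\in\partial g(c)\quad\mbox{for } -1\leq\theta\leq1 .
\end{equation}

We keep $(c,r)$ fixed and move $z$. For $z'=x'+iy'$ near $z$, let $w(z')$ be the holomorphic branch of $\sqrt{(z'-c)^2-r^2}$ with $t'=\Im w(z')>|y'|$. The function $\varphi'=\sqrt{\Phi_{z',t'}}$ is convex and satisfies $\varphi'(c)=r$. Its gradient $q(z')$ at $c$ depends continuously on $z'$. If $q(z')\in\partial g(c)$, then
\[
g(c')\leq r+q(z')\cdot(c'-c)\leq\varphi'(c')\quad\mbox{for all } c',
\]
and \eqref{eq:level} gives $W_\tau(z')=\Im w(z')$. In view of \eqref{eq:segment}, it suffices to find a disc through $z$ on which $q(z')\in q+\R e$.

Consider the map
\[
Z(z')=\frac{(z'-c,\ r)}{w(z')}\in\CC^{d+1}.
\]
It is a biholomorphism from a neighborhood of $z$ onto an open subset of the quadric $Z_1^2+\cdots+Z_d^2-Z_{d+1}^2=1$, with inverse $z'_j=c_j+rZ_j/Z_{d+1}$. Write $w(z')=\alpha'+it'$. By \eqref{eq:alpha} and \eqref{eq:q}, we have $rt'q(z')=\alpha'y'-t'(x'-c)$. Therefore
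\begin{equation}\label{eq:ImZ}
\Im Z(z')=\frac{rt'}{|w(z')|^2}\,\big(q(z'),\,-1\big).
\end{equation}
The complex affine plane $Z(z)+\CC(q,-1)+\CC(e,0)$ meets the quadric in a conic through $Z(z)$, which may be degenerate or the whole plane. In every case the intersection contains a small non-constant holomorphic disc centered at $Z(z)$. On this disc, $\Im Z$ lies in the real span of $(q,-1)$ and $(e,0)$. By \eqref{eq:ImZ}, this means that $q(z')\in q+\R e$, as required.
\end{proof}

\begin{prop}\label{prop:explicit}
Let $\Omega$ be a convex polytope. Then $\MA(W_\tau)=0$ on $\cO\setminus X_\tau$ for every $\tau>0$, and $V_T=W_{r_0}$ for every $T\geq r_0$.
\end{prop}

\begin{proof}
Let $\mathcal D$ be open and relatively compact in $\cO\setminus X_\tau$, and let $v$ be psh with $v\leq W_\tau$ on $\partial\mathcal D$. Suppose that $v>W_\tau$ somewhere in $\mathcal D$. For small $\eta>0$, the function $v-W_\tau+\eta|z|^2$ then attains its maximum at a point of $\mathcal D$. We compose it with the disc of Lemma \ref{lem:disc} through that point. The function $(v-W_\tau)\circ\gamma$ is subharmonic, and the mean of $|\gamma|^2$ over a small circle is strictly larger than $|\gamma(0)|^2$. This contradicts the maximum property. So $W_\tau$ is maximal in $\cO\setminus X_\tau$, and the first assertion follows from (b).

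For $\tau>r_0$ the tube $X_\tau$ is empty, so $W_{r_0}=W_\tau$ is maximal in all of $\cO$. Both $V_T$ and $W_{r_0}$ belong to $\mathcal V$. Hence, for $\eta>0$, the set $\{V_T>W_{r_0}+\eta\}$ is relatively compact in $\cO$, and by maximality it is empty. Together with \eqref{eq:WV}, this proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:total} and the corollaries}\label{sec:total}

For a convex polytope, Proposition \ref{prop:explicit} gives two paths from $V_0$ to $V_T$, namely $t\mapsto V_t$ and $\tau\mapsto W_\tau$. The measure $\MA(U)$ is the differential of an energy, so its integrals along the two paths agree. The first path produces $\int N(t)dt$, and the second can be computed from \eqref{eq:tube}. The following lemma makes this precise without differentiating along either path. In this section $\Omega$ is not assumed convex unless we say so.

\begin{lem}\label{lem:cyclic}
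If $U_0,\dots,U_k\in\mathcal V$ and $U_k=U_0$, then
\begin{equation}\label{eq:cyclic}
\sum_{i=0}^{k-1}\int(U_{i+1}-U_i)\MA(U_i)\geq0 .
\end{equation}
\end{lem}

\begin{proof}
For a continuous psh function $U$ that equals $V_0$ outside a compact set, the Monge-Amp\`ere energy is
\[
E(U)=\frac1{(d+1)!}\sum_{j=0}^d\int(U-V_0)\,(dd^cU)^j\wedge(dd^cV_0)^{d-j}.
\]
Let $U'=U+\phi$ be another such function, and put $U_\theta=U+\theta\phi$ for $0\leq\theta\leq1$. The usual integration by parts (cf. \cite{BB}) produces no boundary terms, and gives
\[
\frac d{d\theta}E(U_\theta)=\int\phi\MA(U_\theta),\qquad
\frac{d^2}{d\theta^2}E(U_\theta)=-\int\frac{d\phi\wedge d^c\phi\wedge(dd^cU_\theta)^{d-1}}{(d-1)!}\leq0 .
\]
Hence $E(U')-E(U)\leq\int(U'-U)\MA(U)$. Summing around the cycle proves \eqref{eq:cyclic} for such functions.

For $U\in\mathcal V$ and $\eta>0$, put $U^\eta=\max(U-\eta,V_0)$. This function equals $V_0$ outside a compact subset of $\cO$. By Stokes' theorem, $\MA(U^\eta)(\cO)=\mu_0(\cO)=N(0)$. As $\eta\to0^+$, we have $U^\eta\to U$ uniformly, so $\MA(U^\eta)\to\MA(U)$ vaguely. All the integrands vanish outside $\cO$, and $U_{i+1}-U_i$ is a uniform limit of continuous functions with compact support in $\cO$. Since the masses in $\cO$ are bounded, we may let $\eta\to0^+$ in \eqref{eq:cyclic} for $U_0^\eta,\dots,U_k^\eta$.
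\end{proof}

\subsection{Proof of Theorem \ref{thm:total}}

We estimate the terms of \eqref{eq:cyclic} along each path. Let $t,t'\geq0$. We have $V_{t'}\leq t'\one_\Omega$ on $\R^d$, so \eqref{eq:contact} gives
\begin{equation}\label{eq:stepV}
\int(V_{t'}-V_t)\MA(V_t)\leq(t'-t)N(t).
\end{equation}

Let $\tau>0$ and $\tau'\geq0$. On $X_\tau$ we have
\[
W_{\tau'}-W_\tau\leq F_{\tau'}-F_\tau\leq\frac{\tau'^2-\tau^2}{2F_\tau}.
\]
The map $y\mapsto\xi=\nabla F_\tau(y)$ is a diffeomorphism of $\R^d$ onto the open unit ball, and $\tau/F_\tau(y)=\sqrt{1-|\xi|^2}$. By \eqref{eq:tube},
\[
\int_{X_\tau}\frac\tau{F_\tau}\MA(W_\tau)=\frac{|\{\varrho\geq\tau\}|}{(2\pi)^d}\int_{|\xi|<1}\sqrt{1-|\xi|^2}\,d\xi
=\frac{\omega_{d+1}}{2(2\pi)^d}\,|\{\varrho\geq\tau\}|=:b(\tau).
\]
Consequently,
\begin{equation}\label{eq:stepW}
\int(W_{\tau'}-W_\tau)\MA(W_\tau)\leq\frac{\tau'^2-\tau^2}{2\tau}\,b(\tau)
\end{equation}
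in each of the following two cases. If $\tau'\leq\tau$, the integrand is nonpositive outside $X_\tau$. If $\Omega$ is a convex polytope, the complement of $X_\tau$ contributes nothing, by Proposition \ref{prop:explicit} and because the integrand vanishes outside $\cO$. For $\tau=0$, the left-hand side of \eqref{eq:stepW} is at most $\tau'N(0)$.

Fix $T\geq r_0$ such that $N=0$ on $[T,\infty)$. Put $t_i=iT/m$ and $\tau_i=ir_0/m$ for $0\leq i\leq m$. Then
\[
\frac{\tau_{i\pm1}^2-\tau_i^2}{2\tau_i}=\frac{r_0}m\Big(\pm1+\frac1{2i}\Big),
\]
and the terms $\frac1{2i}$ contribute $O(m^{-1}\ln m)$ to the sums below.

We first apply Lemma \ref{lem:cyclic} to the cycle
\[
V_{t_0},\ V_{t_1},\ \dots,\ V_{t_m},\ W_{\tau_m},\ W_{\tau_{m-1}},\ \dots,\ W_{\tau_0}=V_{t_0}.
\]
The step from $V_{t_m}$ to $W_{\tau_m}$ contributes a nonpositive term, by \eqref{eq:WV}. Using \eqref{eq:stepV} and \eqref{eq:stepW} for the other steps, and letting $m\to\infty$, we get
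\[
\int_0^TN(t)dt\geq\int_0^{r_0}b(\tau)d\tau=\frac{\omega_{d+1}}{2(2\pi)^d}\int_\Omega\varrho(x)dx .
\]
This is \eqref{eq:total}.

Now let $\Omega$ be a convex polytope. Then $V_{t_m}=W_{\tau_m}$ by Proposition \ref{prop:explicit}, and \eqref{eq:stepW} also holds for $\tau'>\tau$. We may therefore run through the same cycle in the opposite direction, which gives the reverse inequality. So \eqref{eq:total} is an equality for convex polytopes.

By \eqref{eq:rate}, $\cE(\Omega,\Gamma)$ increases with $\Omega$. We approximate a general convex domain by polytopes from inside and from outside. The right-hand side of \eqref{eq:total} converges under both approximations, so equality holds for every convex $\Omega$. This proves Theorem \ref{thm:total}, and with it Theorem \ref{thm:main}.

\subsection{Proof of Corollaries \ref{cor:iso} and \ref{cor:top}}

For $0<\tau<r_0$, we have $\{\varrho>\tau\}+B_\tau\subset\Omega$. The Brunn-Minkowski inequality gives $|\{\varrho>\tau\}|\leq\omega_d(R-\tau)^d$. Hence
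\[
\int_\Omega\varrho\,dx\leq\frac{\omega_d}{d+1}\left(R^{d+1}-(R-r_0)^{d+1}\right).
\]
Since $r_0\leq R$, with equality only for a ball, Corollary \ref{cor:iso} follows.

For Corollary \ref{cor:top}, recall that $1-\lambda_1$ is the minimum of $\|\one_{\R^d\setminus\Omega}f\|_0^2/\|f\|_0^2$ over nonzero $f\in H_s$. Let $c$ be the center of an inscribed ball of radius $r_0$, and put
\[
f(z)=\left(\frac{\sin(sw/d)}{sw/d}\right)^d,\qquad w^2=(z-c)^2-r_0^2 .
\]
This entire function is square integrable on $\R^d$ and satisfies $|f(z)|\leq e^{s(|y|+r_0)}$, so it belongs to $H_s$. Its norm on $\R^d\setminus\Omega$ is bounded for $s\geq1$, while $|f(c)|=e^{r_0s+O(\ln s)}$. By \eqref{eq:point}, we obtain $\ln(1-\lambda_1)\leq-2r_0s+O(\ln s)$.

Conversely, let $\Omega'$ be an open convex polytope that contains $\overline\Omega$, and let $r'$ be its inradius. Let $f\in H_s$ be nonzero, and let $m_f$ be the supremum of $|f|$ on $\R^d\setminus\Omega'$. Then $s^{-1}\ln(|f|/m_f)$ is a competitor for $T\one_{\Omega'}$ when $T$ is large. Proposition \ref{prop:explicit} gives $|f|\leq e^{r's}m_f$ on $\R^d$.

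Take $M>r'$, and define $G_s=G^{\lceil Ms\rceil}$ as in Section \ref{sec:toeplitz}, but with $L$ so small that $\Omega+Q_{L/2}\subset\Omega'$. For $x\in\R^d\setminus\Omega'$, the function $fG_s(\cdot-x)$ has spectrum in a ball of radius $O(s)$ and takes the value $f(x)$ at $x$. By the Cauchy-Schwarz inequality and \eqref{eq:G},
\[
m_f\leq Cs^{d/2}\left(\|\one_{\R^d\setminus\Omega}f\|_0+e^{-Ms}\|f\|_0\right).
\]
Combining the two bounds, we find $\|f\|_0\leq Cs^{d/2}e^{r's}\|\one_{\R^d\setminus\Omega}f\|_0$ for large $s$. Since $r'$ can be taken arbitrarily close to $r_0$, Corollary \ref{cor:top} follows.

\end{document}
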